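\documentclass[11pt,reqno]{amsart}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cU}{\mathcal U}
\newcommand{\cD}{\mathcal D}
\newcommand{\bA}{\mathbf A}
\newcommand{\bS}{\mathbf S}
\newcommand{\sD}{\mathsf D}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{Shock Focusing on Prescribed Curves for the Compressible Euler Equations}
\author{Claude}
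\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct converging shock waves for the three-dimensional Euler equations of an ideal gas with adiabatic exponent $1<\gamma\le3$. Given any smooth closed curve $\Gamma$ and any nonempty closed set $K\subset\Gamma$, the solution has a single toroidal shock, and its pressure and velocity blow up in finite time exactly on $K$. The gas ahead of the shock has positive pressure, stays smooth, and is arbitrarily close to rest. Behind the shock, the final pressure satisfies
\[
p\approx\dist(x,\Gamma)^{2-2\lambda},
\]
where $\lambda$ is Guderley's cylindrical exponent. A shock can thus focus on a knot, an arc or a Cantor set. The proof combines an expansion to all orders in self-similar variables with an energy estimate backward in time.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{The Euler System and Converging Shocks}
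The density $\rho>0$, velocity $u$ and pressure $p>0$ of an ideal gas in $\R^3$ satisfy
\begin{equation}\label{euler}
\begin{cases}
\rho_t+\dv(\rho u)=0,\\
(\rho u)_t+\dv(\rho u\otimes u)+\nabla p=0,\\
E_t+\dv\big((E+p)u\big)=0,
\end{cases}
\qquad E=\frac{\rho|u|^2}2+\frac p{\gamma-1}.
\end{equation}
By a \emph{shock solution} we mean a weak solution which is smooth up to each side of one smooth moving surface, and whose jump satisfies the Lax inequalities and increases the entropy of the gas crossing it. For a solution defined when $t<0$, the \emph{focal set} consists of the points $x$ such that $|u|+p$ is unbounded in every neighborhood of $(x,0)$.

Guderley \cite{Gu} found self-similar spherical and cylindrical shocks which converge into a gas at zero pressure and reach infinite strength at the center or on the axis; see also \cite{La,JT}. Their existence for $1<\gamma\le3$ was proved by Jang, Liu and Schrecker \cite{JLS}. Within radial symmetry, Cialdea, Shkoller and Vicol \cite{CSV} showed that Guderley's shock can arise from shock-free data, and Cialdea \cite{Ci} studied its nonlinear stability. In these works the focal set is a point or a straight line.

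This leaves the question of whether a shock can focus with unbounded amplitude on a curved set, and on which ones. In Whitham's approximate theory, converging cylindrical shocks are unstable and tend to develop corners \cite{Wh,SW}. Bending the axis excites nonradial modes at every scale, so it is not clear that focusing can survive. We show that every closed subset of every smooth closed curve is a focal set.

\subsection{Main Theorem}
Throughout, $\Gamma\subset\R^3$ is a smooth embedded closed curve, or a finite disjoint union of such curves. We begin with a short form of the result.

\begin{theorem}[Rough statement]\label{rough}
Let $1<\gamma\le3$ and let $K\subset\Gamma$ be nonempty and closed. There is a shock solution of \eqref{euler} whose focal set is $K$. Its initial data are bounded, are constant outside a compact set, and have density and pressure bounded away from zero.
\end{theorem}

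For the precise form we need Guderley's cylindrical solution. With $r$ the distance to the axis and $e_r$ the radial unit vector, it is given behind the shock by
\begin{equation}\label{gud}
\rho=R(X),\qquad u=r^{1-\lambda}\bar u(X)e_r,\qquad p=r^{2-2\lambda}\bar p(X),
\end{equation}
where $X=-t/r^\lambda$, $1<\lambda<2$, and the shock is at $X=1$. The profiles are smooth on an interval $[0,X_1]$ with $1<X_1<2$, and $R,\bar p>0$ there (Lemma \ref{profile}).

Near $\Gamma$, let $r=\dist(x,\Gamma)$, $e_r=\nabla r$, and let $s$ be the arclength parameter of the nearest point. Given a smooth function $\varphi\ge0$ on $\Gamma$, we use from now on the variables
\begin{equation}\label{vars}
\theta=\varphi(s)-t,\qquad X=\frac{\theta}{r^\lambda},
\end{equation}
and the exponent $\eps=\min\{1-\frac\lambda2,\,2\lambda-2\}>0$.

\begin{theorem}[Focusing shocks with a detailed asymptotic description]\label{main}
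Let $1<\gamma\le3$ and $p_\infty>0$. There are $r_0,\delta_*>0$ with the following property. Let $\varphi\in C^\infty(\Gamma)$ satisfy $\varphi\ge0$, $\|\varphi\|_{C^2}\le\delta_*$ and $K=\{\varphi=0\}\neq\emptyset$. Then for some $T>0$ there is a shock solution on $\R^3\times[-T,0)$ such that:

\noindent(i) (Front) At each time $t<0$ the shock is a smooth radial graph around $\Gamma$, on which
\[
r=\theta^{1/\lambda}\big(1+O(\theta^{\eps/(2\lambda)})\big).
\]
(ii) (Inner region) Inside the front, $(\rho,u,p)-(1,0,p_\infty)$ and each of its derivatives are $O(|t|^N)$ for every $N$.

\noindent(iii) (Outer region) Outside the front, for $r\le r_0/2$,
\begin{equation}\label{asym}
\rho=R(X)+O(r^{\eps/2}),\quad r^{\lambda-1}u=\bar u(X)e_r+O(r^{\eps/2}),\quad r^{2\lambda-2}p=\bar p(X)+O(r^{\eps/2}).
\end{equation}
Where $\dist(x,\Gamma)\ge2r_0$, the solution equals $(1,0,p_\infty)$.

\noindent(iv) (Final profile) Away from $K$, the flows on both sides of the front are smooth up to $t=0$, and \eqref{asym} holds at $t=0$ with $X=\varphi(s)/r^\lambda$. The focal set is $K$. Just behind the front, over each point of $K$,
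\[
|u|\sim\frac{2}{(\gamma+1)\lambda}|t|^{\frac1\lambda-1},\qquad p\sim\frac2{(\gamma+1)\lambda^2}|t|^{\frac2\lambda-2}\qquad\text{as }t\to0.
\]
\end{theorem}

Every closed subset of $\Gamma$ is the zero set of a smooth nonnegative function, which we may multiply by a small constant. Hence Theorem \ref{main} implies Theorem \ref{rough}.

\begin{remark}
If $\varphi\equiv0$, the whole torus collapses at once onto $\Gamma$, which may be any knot or link. If $\varphi$ has a single zero and $\varphi\approx s^2$ near it, the shock focuses at one point, but at the cylindrical rate. The unshocked gas then fills two cusps $r\lesssim|s|^{2/\lambda}$ at the final time.
\end{remark}

\begin{remark}[Scope of the result]
By (ii), decreasing $T$ makes the data ahead of the shock as close to rest as we wish in any $C^n$ norm. We do not prove that this gas can be taken exactly at rest, and we make no claim of stability. The restriction $\gamma\le3$ enters only through Proposition \ref{jls}.
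\end{remark}

\begin{remark}[Comparison with smooth implosions and wave equations]
Implosions without shocks were constructed by Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS}. Nonradial perturbations were treated in \cite{CGSS}, and Chen \cite{Ch} used axial symmetry to obtain a smooth implosion on a round circle. Those flows are isentropic and have no free boundary.

Several of our tools come from other equations. Blow-up on a given compact set, obtained by delaying the blow-up time by a function vanishing on that set, is due for semilinear waves to Kichenassamy \cite{Ki} and to Cazenave, Martel and Zhao \cite{CMZ}. Solving backward from a sequence of times goes back to Merle \cite{Me}. Expansions with logarithms about an imploding profile, obtained from ODEs with a complex parameter and followed by a backward energy estimate, were used by Shao, Wei and Zhang \cite{SWZ}. Recovering the state ahead of a shock from the state behind it, backward in time, is an idea used in radial symmetry in \cite{CSV}.
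\end{remark}

\subsection{Strategy of Analysis}
The proof has three steps.

\medskip\noindent\textit{-- The leading profile:} We place \eqref{gud} in each normal plane of $\Gamma$, delayed by $\varphi(s)$. Since $|\varphi'|\lesssim\varphi^{1/2}$, a derivative along the curve costs $r^{-\lambda/2}$, while a normal derivative costs $r^{-1}$. As $\lambda<2$, curvature, torsion and delay are all of lower order. So is the pressure $p_\infty$.

\medskip\noindent\textit{-- Linearization:} We remove the errors order by order, correcting both the flow and the front. For each power of $r$ and each angular mode, this is an ODE system with a boundary condition at the shock and a singular point at the sonic line. An energy estimate shows that its determinant is a nonzero meromorphic function of the exponent. Resonances therefore only produce logarithms, and we never need to locate the unstable spectrum.

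\medskip\noindent\textit{-- Control of the perturbation:} The shock problem with a prescribed state ahead is overdetermined backward in time. We keep the front fixed and solve two Cauchy problems on $\R^3$ instead. The first gives the flow behind the front. The jump conditions then determine the trace of the flow ahead, for which the front is spacelike, and the second problem extends this trace.

\medskip
Section \ref{s2} introduces the profile. Section \ref{s3} linearizes the problem and deduces Theorem \ref{main} from two propositions, which are proved in Sections \ref{s4} and \ref{s5}. The appendix contains two lemmas on Taylor series.

\medskip\noindent\textbf{Notations:} We write $f\lesssim g$ if $f$ is at most a constant times $g$, and $f\approx g$ if also $g\lesssim f$. A smooth function is \emph{flat} if each of its derivatives, including the function itself, is uniformly $O(|t|^N)$ for every $N$. We fix a smooth cutoff $0\le\chi\le1$ supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$.

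A \emph{state} is a triple $U=(v,u,p)$, where $v=1/\rho$, and its sound speed is $c=\sqrt{\gamma pv}$. We set $U_\infty=(1,0,p_\infty)$ and $c_\infty=\sqrt{\gamma p_\infty}$. With $D_t=\partial_t+u\cdot\nabla$, a smooth state solves \eqref{euler} if and only if $\cE(U)=0$, where
\[
\cE(U)=\big(D_tv-v\dv u,\ D_tu+v\nabla p,\ D_tp+\gamma p\dv u\big)=\partial_tU+\sum_{j=1}^3A^j(U)\partial_jU .
\]
The matrices $A^j(U)$ are linear in $U$.

\section{Derivation of the Focusing Profile}\label{s2}

\subsection{The cylindrical solution}
Write $V=\lambda X\bar u$ and $C=\lambda X\bar c$, where $\bar c^2=\gamma\bar p/R$. With a dot denoting $X\frac d{dX}$, the ansatz \eqref{gud} solves the planar Euler equations if and only if
\begin{equation}\label{ode}
\begin{split}
(1+V)\dot R/R+\dot V&=2V/\lambda,\\
(1+V)\dot C+\tfrac{\gamma-1}2C\dot V&=C(1+\gamma V/\lambda),\\
(1+V)\dot V+\tfrac1\gamma\big(2C\dot C+C^2\dot R/R\big)&=V(1+V/\lambda)+\tfrac2{\gamma\lambda}C^2 .
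\end{split}
\end{equation}
This system can be solved for $(\dot V,\dot C,\dot R/R)$ where $(1+V)\big((1+V)^2-C^2\big)\ne0$. Elimination gives
\begin{equation}\label{dotV}
\big((1+V)^2-C^2\big)\dot V=G(V,C)
\end{equation}
for a polynomial $G$. We use the cylindrical case of the existence theorem in \cite{JLS}, where the similarity variable is $-X$.

\begin{proposition}[\cite{JLS}]\label{jls}
Let $1<\gamma\le3$. There are $\lambda\in(1,2)$ and a real-analytic solution of \eqref{ode} on $(0,1]$, with $C,R>0$, such that
\begin{equation}\label{strong}
V(1)=-\frac2{\gamma+1},\qquad C(1)=\frac{\sqrt{2\gamma(\gamma-1)}}{\gamma+1},\qquad R(1)=\frac{\gamma+1}{\gamma-1},
\end{equation}
and $(V,C)\to(0,0)$ as $X\to0$. The curve $(V,C)$ is the graph of a decreasing analytic function of $V\in[V(1),0)$.
\end{proposition}

\begin{lemma}\label{profile}
The functions $R,\bar u,\bar c,\bar p$ extend smoothly, as a solution, to an interval $[0,X_1]$ with $1<X_1<2$. On it $R,\bar c,\bar p$ and $1+V$ are positive. The function $1+V-C$ has exactly one zero $X_s$. This zero is simple and lies in $(0,1)$, and $1+V-C<0$ for $X>X_s$.
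\end{lemma}

\begin{proof}
Near $(V,C)=(0,0)$, \eqref{ode} is an analytic autonomous system in $\log X$, with
\[
\dot V=V+O(V^2+C^2),\qquad \dot C/C=1+O(|V|+|C|),\qquad \dot R/R=O(|V|+|C|).
\]
The linear part for $(V,C)$ is the identity. By Poincar\'e's linearization theorem, $V$ and $C$ are analytic in $X$ at $0$. The last two equations then show that $\log(C/X)$ and $\log R$ are analytic at $0$. At $X=1$ we have $0<1+V<C$, so the solution continues a little beyond $X=1$.

Along the decreasing graph, $1+V-C$ has $V$-derivative at least $1$, and it changes sign. So it has one simple zero as a function of $V$, and $G$ vanishes there by \eqref{dotV}. Thus $V$ solves a scalar autonomous ODE with analytic right side. Since $V$ is not constant, $\dot V$ never vanishes on $(0,1]$. The zero is therefore unique and simple in $X$ as well.
\end{proof}

\subsection{Coordinates and jump conditions}
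Let $e=\Gamma'(s)$, choose a smooth orthonormal normal frame $n_1,n_2$, and write
\[
x=\Gamma(s)+z_1n_1+z_2n_2,\qquad z_1+iz_2=re^{i\omega}.
\]
Take $r_0<1/2$ so small that these are coordinates for $r\le2r_0$ and that $J=1-\Gamma''\cdot(x-\Gamma)\ge\frac12$ there. In the variables $(s,z,\theta)$,
\begin{equation}\label{grad}
\partial_t=-\partial_\theta,\qquad \nabla=\nabla_\perp+e\,\partial_e,\qquad \partial_e=J^{-1}\big(\partial_s+\varphi'\partial_\theta-(n_1'\cdot n_2)\partial_\omega\big),
\end{equation}
where $\nabla_\perp=n_1\partial_{z_1}+n_2\partial_{z_2}$. Let $\cE_\perp$ be $\cE$ with $\nabla$ replaced by $\nabla_\perp$. Our leading profile is
\[
U_0=(v_0,u_0,p_0)=\big(1/R(X),\ r^{1-\lambda}\bar u(X)e_r,\ r^{2-2\lambda}\bar p(X)\big),
\]
with $X$ as in \eqref{vars}. It satisfies $\cE_\perp(U_0)=0$.

We look for the front in the form $\theta=\Theta(x)$, that is, $t=\psi(x)$ with
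\[
\psi=\varphi-\Theta,\qquad k=\nabla\psi .
\]
Its normal speed is $1/|k|$. Writing \eqref{euler} as $\partial_tF^0+\sum\partial_jF^j=0$, the Rankine--Hugoniot conditions say that $F_k=F^0-\sum k_jF^j$ takes the same value on both sides. If the state ahead is $U_\infty$, the state behind is (see \cite{CF})
\begin{equation}\label{RH}
\cR(k)=\underbrace{\frac{\big(\gamma-1,\ 2k/|k|^2,\ 2/|k|^2\big)}{\gamma+1}}_{\cR_0(k)}+\frac{\big(2c_\infty^2|k|^2,\ -2c_\infty^2k,\ -(\gamma-1)p_\infty\big)}{\gamma+1}.
\end{equation}
For $0<c_\infty|k|\le\frac12$, the state $\cR(k)$ satisfies
\begin{equation}\label{lax}
1-u\cdot k=v\ge\frac{\gamma-1}{\gamma+1},\qquad c^2|k|^2-v^2=v(1-c_\infty^2|k|^2)\ge\frac34v,\qquad p\ge4p_\infty.
\end{equation}
These jumps are therefore compressive Lax shocks, uniformly in $k$. By \eqref{strong},
\begin{equation}\label{lead}
U_0|_{X=1}=\cR_0(k_0),\qquad k_0=-\nabla r^\lambda=-\lambda r^{\lambda-1}e_r .
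\end{equation}

\subsection{Expansions}
We work on
\[
\Omega=\{x:\ 0<r\le r_0,\ \varphi(s)\le2r^\lambda\},\qquad \cU=\{(x,t):\ x\in\Omega,\ 0\le X\le X_1\}.
\]
The set $\cU$ contains every point of the tube $r\le r_0$ with $t<0$ and $X\le X_1$. Since $\varphi\ge0$, Taylor's formula gives $|\varphi'|^2\le2\|\varphi''\|_\infty\varphi$. Hence
\begin{equation}\label{glaeser}
|\varphi'|\le2\delta_*^{1/2}r^{\lambda/2}\quad\text{on }\Omega.
\end{equation}

\begin{definition}
Let $S^\mu$ be the space of smooth functions on $\cU$ with $|\partial_x^\alpha\partial_t^jf|\lesssim r^{\mu-|\alpha|-\lambda j}$ for all $\alpha,j$, and let $S^\infty=\bigcap_\mu S^\mu$. A \emph{monomial of order} $d+n\lambda/2$ is a function
\[
a(s)\,\varphi'(s)^n\,r^d(\log r)^le^{im\omega}w(X),
\]
where $a,w$ are smooth, $d\in\R$, $m\in\mathbb Z$, and $n,l\ge0$ are integers. We write $f\in\cA^\mu$ if there are monomials $f_i$, of orders at least $\mu$ and tending to infinity, such that for each $N$ we have $f-\sum_{i\le I}f_i\in S^N$ for all large $I$. For states we set
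\[
\bA^\mu=\cA^\mu\times(\cA^{\mu+1-\lambda})^3\times\cA^{\mu+2-2\lambda},
\]
and define $\bS^\mu$ in the same way. We also use these classes for functions defined only for small $r$.
\end{definition}

Thus $U_0\in\bA^0$, and $\mu$ measures size relative to $U_0$.

\begin{lemma}\label{calc}
(i) $\cA^\mu\subset S^{\mu'}$ for $\mu'<\mu$, and $\cA^\mu\cA^\nu\subset\cA^{\mu+\nu}$.

\noindent(ii) The operators $\nabla_\perp$, $\partial_\theta$, $\partial_e$ map $\cA^\mu$ to $\cA^{\mu-1}$, $\cA^{\mu-\lambda}$, $\cA^{\mu-\lambda/2}$, respectively.

\noindent(iii) Let $h\in\cA^{\lambda+\eps}$ be real and independent of $\theta$, and let $f\in\cA^\mu$. Then $f|_{\theta=r^\lambda+h}\in\cA^\mu$, with expansion $\sum_n\frac{h^n}{n!}\partial_\theta^nf|_{X=1}$. The $n$th term lies in $\cA^{\mu+n\eps}$.

\noindent(iv) If $k$ is real and $k-k_0\in\cA^{\lambda-1+\eps}$, then $\cR_0(k)\in\bA^0$, with expansion given by the Taylor series of $\cR_0$ at $k_0$. The $n$th term lies in $\bA^{n\eps}$.
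\end{lemma}

\begin{proof}
By \eqref{glaeser} and $\lambda<2$, we have $\varphi'\in S^{\lambda/2}$ and $\varphi,\theta\in S^\lambda$. Also $r^d\in S^d$ and $X,e^{i\omega}\in S^0$. This gives (i).

It suffices to check (ii) on monomials. The geometric series gives $J^{-1}\in\cA^0$. In $\partial_e$, the operator $\partial_s$ removes at most one factor $\varphi'$, the operator $\varphi'\partial_\theta$ changes the order by $\lambda/2-\lambda$, and $\partial_\omega$ preserves it. The other two claims are immediate.

Parts (iii) and (iv) follow from Taylor's formula with integral remainder. By the chain rule, the $n$th remainders lie in $S^{\mu+n\eps-1}$ and $\bS^{n\eps-1}$. In (iv) we use that the three components of $\cR_0$ are homogeneous of degrees $0,-1,-2$, and that their derivatives at $k_0$ are finite sums of monomials.
\end{proof}

\section{Linearization and Reduction to Two Propositions}\label{s3}

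Besides the interior error $\cE(U)$, a pair $(U,\Theta)$ generates the boundary error
\[
\cB(U,\Theta)=U|_{\theta=\Theta}-\cR(\nabla\varphi-\nabla\Theta).
\]
Let $L$ be the linearization of $\cE_\perp$ at $U_0$, and let
\[
B(\hat U,\hat\Theta)=\hat U|_{X=1}+\hat\Theta\,\partial_\theta U_0|_{X=1}+\cR_0'(k_0)\nabla_\perp\hat\Theta .
\]
Both operators commute with multiplication by functions of $s$. Functions describing the front are always independent of $\theta$.

\begin{lemma}\label{lin}
We have $\cE(U_0)\in\bA^{\eps-\lambda}$ and $\cB(U_0,r^\lambda)\in\bA^\eps$. Moreover, let $j\ge1$, and let $U\in U_0+\bA^\eps$, $\Theta\in r^\lambda+\cA^{\lambda+\eps}$, $\hat U\in\bA^{j\eps}$ and $\hat\Theta\in\cA^{\lambda+j\eps}$ be real. Then
\begin{align*}
\cE(U+\hat U)-\cE(U)-L\hat U&\in\bA^{(j+1)\eps-\lambda},\\
\cB(U+\hat U,\Theta+\hat\Theta)-\cB(U,\Theta)-B(\hat U,\hat\Theta)&\in\bA^{(j+1)\eps}.
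\end{align*}
\end{lemma}

\begin{proof}
By Lemma \ref{calc}, the bilinear part of $\cE_\perp$ maps $\bA^\mu\times\bA^\nu$ to $\bA^{\mu+\nu-\lambda}$. The bilinear expression $\cE-\cE_\perp$ contains $\partial_e$ in place of $\nabla_\perp$, so it gains a further $1-\lambda/2\ge\eps$. This proves both claims about $\cE$.

Next, $\nabla\varphi\in\cA^{\lambda/2}\subset\cA^{\lambda-1+\eps}$, so $k-k_0\in\cA^{\lambda-1+\eps}$. The increment of $k$ is $-\nabla_\perp\hat\Theta$ modulo $\cA^{\lambda-1+(j+1)\eps}$. The second summand in \eqref{RH} lies in $\bA^{2\lambda-2}$, and its increment lies in $\bA^{2\lambda-2+j\eps}$. The claims about $\cB$ now follow from \eqref{lead} and Lemma \ref{calc}(iii),(iv).
\end{proof}

\subsection{Existence of a solution near the profile}
The first proposition provides the front and an approximate flow behind it. Given $T_0>0$, let $\cD$ be the set of points with $-T_0\le t\le0$ which lie in $\cU$ or satisfy $\dist(x,\Gamma)\ge r_0$.

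\begin{proposition}[Approximate solution]\label{approx}
There are positive $\eta,r_0,\delta_*,T_0$, with $1+3\eta\le X_1$ and $\delta_*+T_0\le\frac12(r_0/2)^\lambda$, such that for each $\varphi$ as in Theorem \ref{main} there are $\Theta$ on $\Omega$ and a smooth state $U^a$ on $\cD$ with the following properties.

\noindent(a) $\Theta-r^\lambda\in S^{\lambda+\eps/2}$, $\ |\Theta-r^\lambda|+r|\nabla(\Theta-r^\lambda)|\le\eta r^\lambda$, and $0<c_\infty|k|\le\frac12$.

\noindent(b) On $\cD\cap\cU$, the difference $U^a-U_0$ satisfies the bounds of $\bS^{\eps/2}$, and $v^a\approx1$, $p^a\approx r^{2-2\lambda}$. Elsewhere $U^a=U_\infty$.

\noindent(c) $\cE(U^a)$ is flat on $\cD$.

\noindent(d) On $\{-T_0\le\psi<0\}$, every derivative of $U^a(x,\psi(x))-\cR(k(x))$ is $O(|\psi|^N)$ for all $N$.
\end{proposition}

The second proposition removes flat errors.

\begin{proposition}[Backward solvability]\label{back}
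Let $\tilde U$ be a smooth state on $\R^3\times[-T_0,0)$, equal to $U_\infty$ outside a fixed compact set, with $\tilde v,\tilde p\gtrsim1$. Assume that each derivative of $\tilde U$ is bounded by a negative power of $|t|$. Assume also that
\begin{equation}\label{typeI}
|\nabla^nf|\lesssim|t|^{-1-n}\qquad(n\ge0)
\end{equation}
for each $f$ among
\[
\tilde u,\quad\tilde c,\quad\nabla\tilde u,\quad\nabla\tilde c,\quad\tilde c\,\nabla\log\tilde p,\quad\tilde c\,\nabla\log\tilde v,\quad(\partial_t+\tilde u\cdot\nabla)\log\tilde c .
\]
Let $a$ be a function such that $a\,\cE(\tilde U)$ is smooth and flat. Then for some $T>0$ there is a smooth state $U$ on $\R^3\times[-T,0)$ such that:

\noindent(i) $U-\tilde U$ is flat, and $\cE(U)=0$ wherever $a=1$.

\noindent(ii) Let $O_t$ be a smooth family of open sets with compact smooth boundaries, expanding as $t$ increases with normal speed larger than $|u|+c$. If $a\,\cE(\tilde U)=0$ on these sets, then $U=\tilde U$ on them.
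\end{proposition}

Both proofs are deferred. We now show that the two propositions, together with Lemma \ref{taylor}, give the theorem.

\begin{proof}[Proof of Theorem \ref{main}]
We decrease $T$ finitely many times without comment.

\smallskip\noindent\emph{Step 1: the front.} By (a), $\partial_r\Theta\approx r^{\lambda-1}$. For $-T_0\le t<0$, the equation $\Theta=\varphi(s)-t$ therefore has exactly one root on each normal ray. The root is smaller than $r_0/2$ and satisfies (i) of the theorem. Let $O_t^-$ and $O_t^+$ be the interior and exterior of the resulting tori, and let $\Sigma=\{t=\psi(x)\}$. In the part of $O_t^+$ inside the tube we have $X\le1+\eta$.

\smallskip\noindent\emph{Step 2: the flow behind the front.} For $i=1,2$, let $0\le\chi_i(X)\le1$ be smooth, equal to $1$ for $X\le1+i\eta$ and to $0$ for $X\ge1+(i+1)\eta$. Extend $\chi_i$ by $1$ outside the tube and by $0$ on $\Gamma$. Set
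\[
\tilde U=\chi_2U^a+(1-\chi_2)\big(1,0,\theta^{2/\lambda-2}\big).
\]
In the tube, let $d=r+\theta^{1/\lambda}\ge|t|^{1/\lambda}$. We have $|\nabla\theta|\lesssim\theta^{1/2}$, and the higher derivatives of $\theta$ are bounded. With (b), this gives $\tilde v\approx1$ and $\tilde p\approx d^{2-2\lambda}$, and shows that $\tilde U$ satisfies the bounds of $\bS^0$ with $d$ in place of $r$. Each $f$ in Proposition \ref{back} then obeys $|\nabla^nf|\lesssim d^{-\lambda-n}\lesssim|t|^{-1-n}$.

By (c), $\chi_1\cE(\tilde U)$ is flat. Proposition \ref{back} with $a=\chi_1$ gives a state $U^+$ which solves the Euler equations in $O_t^+$, with $U^+-U^a$ flat there. Part (ii) of that proposition shows that $U^+=U_\infty$ on $\{\dist(x,\Gamma)>r_0+2c_\infty|t|\}$.

\smallskip\noindent\emph{Step 3: the trace ahead of the front.} On $\{-T\le\psi<0\}$ we use the terminology of Lemma \ref{taylor} with weight $w=|\psi|$. Since $|\psi|\le\Theta\lesssim r^\lambda$, the functions $\psi$, $k$ and $\cR(k)$ are tempered. By (d) and Step 2, the difference
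\[
F_k(U^+|_\Sigma)-F_k(U_\infty)=F_k(U^+|_\Sigma)-F_k(\cR(k))
\]
is negligible. The derivative of $F_k$ at $U_\infty$ is $(F^0)'(U_\infty)\big(I-\sum k_jA^j(U_\infty)\big)$, and the second factor has eigenvalues $1$ and $1\pm c_\infty|k|$. The inverse function theorem thus applies uniformly on the compact set $c_\infty|k|\le\frac12$. It gives a negligible function $Z(x)$ with
\begin{equation}\label{jump}
F_k(U_\infty+Z)=F_k(U^+|_\Sigma).
\end{equation}

\smallskip\noindent\emph{Step 4: the flow ahead of the front.} Apply Lemma \ref{taylor} along $\Sigma$, with $\ell=w=|\psi|$ and $\delta=\frac12$, to the state
\[
U_\infty+\chi\big(2(t-\psi)/\psi\big)Z .
\]
We obtain a state $\check U$ with trace $U_\infty+Z$ on $\Sigma$, such that $\cE(\check U)$ vanishes to infinite order on $\Sigma$. The difference $\check U-U_\infty$ is negligible and supported where $\frac12|\psi|\le|t|\le\frac32|\psi|$. For small $|t|$ it extends by zero to a flat function on $\R^3$.

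Let $a$ be the indicator function of $\{x\in O_t^-\}$. Then $a\,\cE(\check U)$ is smooth and flat. Proposition \ref{back} gives a state $U^-$ which solves the Euler equations in $O_t^-$, with $U^--U_\infty$ flat. The sets $O_t^+$ expand with speed $1/|k|\ge2c_\infty>|u^-|+c^-$. Hence $U^-=\check U$ on $O_t^+$, and in particular $U^-|_\Sigma=U_\infty+Z$.

\smallskip\noindent\emph{Step 5: conclusion.} Let $U=U^\pm$ on $O_t^\pm$. By \eqref{jump}, this is a weak solution. Its traces differ from $\cR(k)$ and $U_\infty$ by $O(|t|^N)$ for all $N$. By \eqref{lax}, the jump is a compressive Lax shock, and so it increases the entropy \cite{CF}.

Step 4 gives (ii). Behind the front, $|t|\le\theta\lesssim r^\lambda$, so (b) and Step 2 give (iii). Flat functions extend smoothly to $t=0$, and $U^a$ is smooth up to $t=0$ away from $K$. Thus no point outside $K$ is focal. Over a point of $K$ we have $\theta=|t|$, and (i), \eqref{asym} and \eqref{lead} give the rates in (iv).
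\end{proof}

\section{The Linearized Problem and the Reduction of the Generated Error}\label{s4}

\subsection{The linearized problem}
Let $e_\omega=\partial_\omega e_r$ and $c_0=r^{1-\lambda}\bar c(X)$. We write $\hat U=(\hat v,\hat u,\hat p)=PY$, where
\[
Y=\Big(\frac{\hat p}{\gamma p_0}-\frac{\hat u\cdot e_r}{c_0},\ \ \frac{\hat u\cdot e_\omega}{c_0},\ \ \frac{\hat u\cdot e}{c_0},\ \ \frac{\hat p}{\gamma p_0}+\frac{\hat v}{v_0},\ \ \frac{\hat p}{\gamma p_0}+\frac{\hat u\cdot e_r}{c_0}\Big).
\]
The matrix $P$ maps $(\cA^\mu)^5$ onto $\bA^\mu$. The components of $Y$ are the characteristic variables in the radial direction. By rotation and scaling invariance,
\[
P^{-1}LP=\partial_t+r^{1-\lambda}\Lambda(X)\partial_r+r^{-\lambda}\big(E_1(X)\partial_\omega+E_0(X)\big),
\]
where $\Lambda=\diag(\bar u-\bar c,\bar u,\bar u,\bar u,\bar u+\bar c)$ and $E_0,E_1$ are smooth on $[0,X_1]$.

\begin{lemma}\label{model}
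Let $\mu_0\in\R$, $m\in\mathbb Z$, $l\in\{0,1,\dots\}$, $g\in C^\infty([0,X_1];\mathbb C^5)$ and $h\in\mathbb C^5$. The system
\begin{equation}\label{modelsys}
L\hat U=r^{\mu_0-\lambda}(\log r)^le^{im\omega}Pg,\qquad B(\hat U,\hat\Theta)=r^{\mu_0}(\log r)^le^{im\omega}P|_{X=1}h
\end{equation}
has a solution of the form
\[
\hat U=r^{\mu_0}e^{im\omega}\sum_{n=0}^{n_0}(\log r)^nPy_n(X),\qquad \hat\Theta=r^{\lambda+\mu_0}e^{im\omega}\sum_{n=0}^{n_0}(\log r)^nf_n,
\]
with $y_n$ smooth on $[0,X_1]$ and $f_n\in\mathbb C$.
\end{lemma}

\begin{proof}
\emph{Step 1: reduction to a matrix.} First take $l=0$ and replace $\mu_0$ by a complex parameter $\mu$. For $\hat U=r^\mu e^{im\omega}Py(X)$ and $\hat\Theta=fr^{\lambda+\mu}e^{im\omega}$, system \eqref{modelsys} reads
\begin{equation}\label{bvp}
-\sD y'+\mu\Lambda y+\mathsf Ey=g,\qquad y(1)+f(\mu b_1+b_0)=h .
\end{equation}
Here $\mathsf E=imE_1+E_0$, the vectors $b_0,b_1$ do not depend on $\mu$, and
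\[
\sD=I+\lambda X\Lambda=\diag(1+V-C,\ 1+V,\ 1+V,\ 1+V,\ 1+V+C).
\]
To compute $b_1$, note that the term of $\nabla_\perp\hat\Theta$ containing the factor $\mu$ is $-\frac\mu\lambda fr^\mu e^{im\omega}k_0$. By homogeneity, $\cR_0'(k_0)k_0=-(0,u_0,2p_0)|_{X=1}$. Hence the first component of $b_1$ is
\begin{equation}\label{b1}
\frac1\lambda\Big(\frac2\gamma-\frac{V(1)}{C(1)}\Big)>0 .
\end{equation}

By Lemma \ref{fuchs}, for each $\xi\in\mathbb C^4$ the differential equation in \eqref{bvp} has a smooth solution whose last four components equal $\xi$ at $X_s$. This solution is linear in $(\xi,g)$ and meromorphic in $\mu$. The boundary condition becomes a $5\times5$ linear system for $(\xi,f)$ with meromorphic coefficients.

\smallskip\noindent\emph{Step 2: the determinant is not identically zero.} Let $\mu$ be real, negative and large, outside the discrete exceptional set of Lemma \ref{fuchs}. Let $(y,f)$ solve \eqref{bvp} with $g=0$ and $h=0$. On $[X_s,1]$, the function $\tilde y=X^{-\mu/\lambda}y$ satisfies
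\begin{equation}\label{tilde}
-\sD\tilde y'+\frac{|\mu|}{\lambda X}\tilde y+\mathsf E\tilde y=0 .
\end{equation}
By \eqref{b1} and the boundary condition, $|\tilde y(1)|$ is at most a constant times the modulus of its first component, uniformly for large $|\mu|$. The first entry of $\sD(1)$ is negative. We can therefore choose $\mathsf N=\diag(N,1,1,1,1)$, with $N\ge1$ independent of $\mu$, so that $\langle\mathsf N\sD\tilde y,\tilde y\rangle\le0$ at $X=1$. At $X_s$ the same quantity is nonnegative, because $\sD(X_s)\ge0$.

Pair \eqref{tilde} with $\mathsf N\tilde y$, take real parts and integrate by parts. Both boundary terms have the favorable sign, so
\[
|\mu|\int_{X_s}^1|\tilde y|^2\,dX\lesssim\int_{X_s}^1|\tilde y|^2\,dX,
\]
with a constant independent of $\mu$. For large $|\mu|$ this forces $y=0$ on $[X_s,1]$. Then $\xi=0$, and $f=0$ by \eqref{b1}.

\smallskip\noindent\emph{Step 3: logarithms.} By Cramer's rule, \eqref{bvp} has a solution $(y,f)(\mu)$ which is meromorphic on $\mathbb C$. Integrate over a small circle about $\mu_0$ that encloses no other pole, and set
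\[
(\hat U,\hat\Theta)=\frac{l!}{2\pi i}\oint\frac{r^\mu e^{im\omega}\big(Py(X,\mu),\ r^\lambda f(\mu)\big)}{(\mu-\mu_0)^{l+1}}\,d\mu .
\]
Cauchy's formula gives \eqref{modelsys}, and the residue theorem gives the stated form.
\end{proof}

\subsection{Reduction of the generated error}

\begin{proof}[Proof of Proposition \ref{approx}]
\emph{Step 1: the formal solution.} We construct real $U_j\in\bA^{j\eps}$ and $\Theta_j\in\cA^{\lambda+j\eps}$, $j\ge1$, such that the partial sums $U^{(j)}=U_0+\sum_{1\le i<j}U_i$ and $\Theta^{(j)}=r^\lambda+\sum_{1\le i<j}\Theta_i$ satisfy
\begin{equation}\label{ind}
\cE(U^{(j)})\in\bA^{j\eps-\lambda},\qquad\cB(U^{(j)},\Theta^{(j)})\in\bA^{j\eps}.
\end{equation}
For $j=1$ this is Lemma \ref{lin}. Assume \eqref{ind}. Modulo $\bA^{(j+1)\eps-\lambda}\times\bA^{(j+1)\eps}$, the pair of errors is a finite sum of right sides of \eqref{modelsys}. Each is multiplied by a factor $a(s)\varphi'(s)^n$ with $\mu_0+n\lambda/2\ge j\eps$. Multiply the solutions from Lemma \ref{model} by the same factors, add them, and let $(U_j,\Theta_j)$ be minus the real part of the sum. Lemma \ref{lin} gives \eqref{ind} for $j+1$.

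\smallskip\noindent\emph{Step 2: summation.} Fix $\eta$ small, depending only on the profile. Using \eqref{glaeser}, choose $r_0$ and then $\delta_*,T_0$ so small that $\delta_*+T_0\le\frac12(r_0/2)^\lambda$ and
\[
c_\infty|k_0|\le\eta,\qquad|\nabla\varphi|\le\eta|k_0|\qquad\text{on }\Omega .
\]
Set
\[
U=U_0+\sum_{j\ge1}\chi(r/\delta_j)U_j,\qquad\Theta=r^\lambda+\sum_{j\ge1}\chi(r/\delta_j)\Theta_j .
\]
By Lemma \ref{calc}(i), the $j$th pair of summands tends to zero in $\bS^{(j-1/2)\eps}\times S^{\lambda+(j-1/2)\eps}$ as $\delta_j\to0$. Choose $\delta_j\downarrow0$ so that the sum of its seminorms with at most $j$ derivatives is at most $2^{-j}\eta$.

Then (a) holds and $U-U_0\in\bS^{\eps/2}$. The pair $(U,\Theta)$ differs from $(U^{(j)},\Theta^{(j)})$ by an element of $\bS^{(j-1/2)\eps}\times S^{\lambda+(j-1/2)\eps}$. Since $j$ is arbitrary, \eqref{ind} shows that the components of $\cE(U)$ and $\cB(U,\Theta)$ lie in $S^\infty$.

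By \eqref{RH}, \eqref{lead} and our choices, the three components of $\cB(U,\Theta)$ are $O(\eta)$, $O(\eta r^{1-\lambda})$ and $O(\eta r^{2-2\lambda})$ on all of $\Omega$. The constants depend only on the profile. Replace $U$ by $U-\cB(U,\Theta)$. For small $\eta$ we still have $v\approx1$, $p\approx r^{2-2\lambda}$ and $\cE(U)\in S^\infty$, and now
\begin{equation}\label{exact}
U=\cR(k)\quad\text{on }\Sigma=\{t=\psi(x),\ x\in\Omega\}.
\end{equation}

\smallskip\noindent\emph{Step 3: correction along the front.} On $\Sigma$, the matrix $I-\sum k_jA^j(U)$ has eigenvalues $v$ and $v\pm c|k|$. By \eqref{lax} they are bounded away from zero, so the inverse is tempered for the weight $w=r$. Apply Lemma \ref{taylor} with $\ell=r^\lambda$ and small $\delta$. After this correction the conclusions of Step 2 still hold, and $\cE(U)$ vanishes to infinite order on $\Sigma$.

Next replace $U$ by $\chi(r/r_0)U+(1-\chi(r/r_0))U_\infty$, and regard it as a state on $\cD$. Nothing changes near $\Sigma\cap\cD$, where $r<r_0/2$.

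\smallskip\noindent\emph{Step 4: correction at the final time.} Apply Lemma \ref{taylor} along $\cD\cap\{t=0\}$, with $\ell=1$, $w=\min\{\dist(x,\Gamma),r_0\}$ and small $\delta$. Call the correction $W$ and let $U^a=U+W$. The function $W$ vanishes outside the tube, and (b) holds. All derivatives of $\cE(U^a)$ are bounded on $\cD$ and vanish at $t=0$. If $(x,t)\in\cD$, then $\{x\}\times[t,0]\subset\cD$. Taylor's formula in $t$ therefore gives (c).

By \eqref{exact} and $|\psi|\lesssim r^\lambda$, (d) follows once we show that each derivative of $W$ is $O(|t|^N)$ at points $(x,t)\in\Sigma$ with $-T_0\le t<0$. If $\varphi(s)\le|t|$, then $r^\lambda\lesssim|t|$, and this holds because $W$ is negligible.

If $\varphi(s)>|t|$, move inward along the normal ray to the point $x'$ where $\psi(x')=0$. The radius changes by a bounded factor, and $|x-x'|\lesssim|t|r^{1-\lambda}$. By Step 3, $\cE(U)$ vanishes to infinite order at $(x',0)$, so $W$ vanishes to infinite order at $(x',t)$. Since $W$ is negligible, Taylor's formula bounds each of its derivatives at $(x,t)$ by a constant times $(|t|r^{1-\lambda})^Nr^{N(\lambda-1)}=|t|^N$.
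\end{proof}

\section{Control of the Perturbation}\label{s5}

\begin{proof}[Proof of Proposition \ref{back}]
\emph{Step 1: the perturbation equation.} In the unknowns $q=\log p$, $u$ and $\sigma=\log(pv^\gamma)$, the Euler equations read
\[
D_tq+\gamma\dv u=0,\qquad D_tu+\frac{c^2}\gamma\nabla q=0,\qquad D_t\sigma=0 .
\]
We require the left sides for $U$ to equal $1-a$ times those for $\tilde U$. Put
\[
W=(W_1,W_2,W_3)=\Big(q-\tilde q,\ \frac{u-\tilde u}{\tilde c},\ \sigma-\tilde\sigma\Big),\qquad \kappa(W)=\frac{c^2}{\tilde c^2}=\exp\frac{(\gamma-1)W_1+W_3}\gamma .
\]
With $D_t=\partial_t+(\tilde u+\tilde cW_2)\cdot\nabla$, the system becomes
\begin{equation}\label{W}
\begin{split}
D_tW_1+\gamma\tilde c\dv W_2+W_2\cdot(\tilde c\,\nabla\tilde q+\gamma\nabla\tilde c)&=G_1,\\
D_tW_2+\tfrac{\kappa}\gamma\tilde c\,\nabla W_1+W_2D_t\log\tilde c+W_2\cdot\nabla\tilde u+\tfrac{\kappa-1}\gamma\tilde c\,\nabla\tilde q&=G_2,\\
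D_tW_3+W_2\cdot\tilde c\,\nabla\tilde\sigma&=G_3 .
\end{split}
\end{equation}
The source $G$ is flat and compactly supported, and it vanishes where $a\,\cE(\tilde U)$ does. We write \eqref{W} as
\[
\partial_tW+\sum_jM^j(x,t,W)\partial_jW+M^0(x,t,W)W=G .
\]
The matrix $H(W)=\diag(\kappa/\gamma^2,1,1,1,1)$ is a symmetrizer. Moreover, $M^j=M^j(x,t,0)+\tilde c\,N^j(W)$, where $N^j$ is smooth and $N^j(0)=0$.

\smallskip\noindent\emph{Step 2: the energy estimate.} Let $\tau=-t\le1$ and
\[
E_m(\tau)^2=\sum_{|\alpha|\le m}\tau^{2|\alpha|}\int_{\R^3}H(W)\partial^\alpha W\cdot\partial^\alpha W\,dx .
\]
We claim that, as long as $\|W\|_{W^{1,\infty}}\le1$,
\begin{equation}\label{energy}
\frac{d}{d\tau}E_m\le\frac{C_m}\tau E_m+C_{m,N}\tau^N\qquad\text{for all }m,N .
\end{equation}
By \eqref{typeI} and \eqref{W}, $|\partial_tH|+|\nabla(HM^j)|\lesssim\tau^{-1}$. Differentiating the weights also costs $\tau^{-1}$. It remains to bound the commutators and the term $M^0W$.

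For $|\beta|\ge1$, \eqref{typeI} gives $|\partial^\beta M^j(x,t,0)|\lesssim\tau^{-|\beta|}$. By Leibniz's rule,
\[
\tau^{|\alpha|}\big\|[\partial^\alpha,M^j(x,t,0)]\partial_jW\big\|_{L^2}\lesssim\tau^{-1}E_m .
\]
For the other terms, fix $\tau$ and use the variable $y=x/\tau$, so that $E_m\approx\tau^{3/2}\|W\|_{H^m_y}$. The functions $\tau\tilde c$ and $\tau M^0$ have bounded derivatives of every order in $(y,W)$. Also
\[
\|\nabla_yW\|_\infty\le\tau,\qquad\|\nabla_y(\tilde cN^j(W))\|_\infty\lesssim1,\qquad\|\tilde cN^j(W)\|_{H^m_y}\lesssim\tau^{-1}\|W\|_{H^m_y}.
\]
The Moser composition and commutator inequalities \cite[Chapter 2]{Ma} now give
\[
\big\|[\partial_y^\alpha,\tilde cN^j(W)]\tau^{-1}\partial_{y_j}W\big\|_{L^2_y}+\|M^0W\|_{H^m_y}\lesssim\tau^{-1}\|W\|_{H^m_y}.
\]
This proves \eqref{energy}.

\smallskip\noindent\emph{Step 3: closing the bootstrap.} Let $W^{(n)}$ solve \eqref{W} for $\tau\ge1/n$, with $W^{(n)}=0$ at $\tau=1/n$. By the local theory for symmetric hyperbolic systems \cite[Chapter 2]{Ma}, it exists in every $H^m$ as long as its $W^{1,\infty}$ norm stays bounded. While that norm is at most $1$, integrating \eqref{energy} with $N\ge C_m$ gives
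\begin{equation}\label{flat}
E_m(\tau)\le C_{m,N}\tau^{N+1},
\end{equation}
uniformly in $n$. Taking $m=3$ and $N$ large, Sobolev's inequality improves the bound to $\|W^{(n)}\|_{W^{1,\infty}}\le\frac12$ for $\tau\le T$, with $T$ independent of $n$. So $W^{(n)}$ exists up to $\tau=T$ and satisfies \eqref{flat} for every $m$.

The equation gives the same decay for time derivatives. A subsequence converges locally smoothly to a flat solution $W$ of \eqref{W} which satisfies \eqref{flat}. This proves (i).

\smallskip\noindent\emph{Step 4: domain of dependence.} In the situation of (ii), let $I(\tau)=\int_{O_{-\tau}}HW\cdot W\,dx$. The source vanishes on $O_{-\tau}$. As $\tau$ increases, the boundary recedes faster than every characteristic speed, so the boundary term in $I'$ is nonpositive. Hence $I'\le C_0'I/\tau$ for a constant $C_0'$. Since $\tau^{-C_0'}I\to0$ as $\tau\to0$ by \eqref{flat}, we get $I\equiv0$.
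\end{proof}

\appendix
\section{Taylor Expansions at the Sonic Point and Along a Hypersurface}

The first lemma is the method of Frobenius with smooth coefficients and a parameter. We keep the notation of \eqref{bvp}.

\begin{lemma}\label{fuchs}
For $\mu$ outside a discrete subset of $\mathbb C$, the equation $-\sD y'+\mu\Lambda y+\mathsf Ey=g$ has a solution $y\in C^\infty([0,X_1])$ whose last four components at $X_s$ equal any given $\xi\in\mathbb C^4$. It is linear in $(\xi,g)$, and meromorphic in $\mu$ with values in every $C^n([0,X_1])$.
\end{lemma}

\begin{proof}
Let $\zeta=X-X_s$. By Lemma \ref{profile}, $\zeta\sD^{-1}$ is smooth, and the equation reads
\[
\zeta y'=My+F,\qquad M=\zeta\sD^{-1}(\mu\Lambda+\mathsf E),\qquad F=-\zeta\sD^{-1}g .
\]
At $\zeta=0$, only the first rows of $M$ and $F$ can be nonzero. The eigenvalues of $M(0)$ are therefore $0$ and $\beta(\mu)=M_{11}(0)$. Since $\Lambda_{11}(X_s)=-1/(\lambda X_s)\ne0$, the function $\beta$ is affine and not constant. Exclude the $\mu$ for which $\beta(\mu)\in\{0,1,2,\dots\}$.

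The relation $M(0)y(0)+F(0)=0$ then determines the first component of $y$ at $\zeta=0$. The higher Taylor coefficients are found by inverting $n-M(0)$ for $n\ge1$. All of them are rational in $\mu$.

Restrict $\mu$ to a disc and take an integer $N>\sup\|M\|$. Let $y_N$ be the Taylor polynomial of degree $N-1$, so that $F_N=My_N+F-\zeta y_N'=O(\zeta^N)$. We solve
\[
w(\zeta)=\int_0^\zeta(Mw+F_N)(\zeta')\,\frac{d\zeta'}{\zeta'}
\]
in the norm $\sup|\zeta|^{-N}|w|$. The linear part has norm at most $\sup\|M\|/N<1$ and is holomorphic in $\mu$. There is thus a unique solution, and it is meromorphic in $\mu$.

The differential equation gives $w^{(j)}=O(|\zeta|^{N-j})$, locally uniformly in $\mu$ away from the poles. So $y=y_N+w$ is meromorphic with values in $C^{N-1}$. By uniqueness, $y$ does not change when $N$ increases. It is therefore smooth, and it does not depend on the disc.
\end{proof}

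The second lemma is Borel's lemma with weights. Let $\omega_0\subset\R^3$ carry a weight $w:\omega_0\to(0,1]$. A smooth function on a subset of $\omega_0\times\R$ is \emph{tempered} if each of its derivatives is $O(w(x)^{-N})$ for some $N$. It is \emph{negligible} if each of its derivatives is $O(w(x)^N)$ for all $N$.

\begin{lemma}\label{taylor}
Let $\psi$, $\ell$ and $1/\ell$ be tempered functions on $\omega_0$, with $\ell>0$, and let $\Sigma$ be the graph $t=\psi(x)$. Let $U$ be a tempered state, smooth up to $\Sigma$, with $\cE(U)$ negligible. Assume that $I-\sum\partial_j\psi\,A^j(U)$ has a tempered inverse on $\Sigma$. Then for each $\delta>0$ there is a negligible $W$ on $\omega_0\times\R$ such that:

\noindent(i) $W=0$ on $\Sigma$, $|W|\le\delta$, and $W$ is supported in $|t-\psi|\le\delta\ell$.

\noindent(ii) $\cE(U+W)$ is negligible and vanishes to infinite order on $\Sigma$.

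\noindent(iii) If $\cE(U)$ vanishes to infinite order at $(x,\psi(x))$, then $W$ vanishes to infinite order on $\{x\}\times\R$.
\end{lemma}

\begin{proof}
Let $\zeta=(t-\psi)/\ell$ and insert the formal series $W=\sum_{n\ge1}a_n(x)\zeta^n$. The coefficient of $\zeta^{n-1}$ in $\cE(U+W)$ is
\[
\frac n\ell\Big(I-\sum_j\partial_j\psi\,A^j(U|_\Sigma)\Big)a_n+Q_n+e_{n-1}.
\]
Here $e_{n-1}$ is the corresponding coefficient of $\cE(U)$. The term $Q_n$ is a polynomial in $a_1,\dots,a_{n-1}$ and their derivatives, with tempered coefficients and no constant term.

Setting these expressions equal to zero defines the $a_n$ recursively. By induction they are negligible, and they vanish to infinite order at every $x$ as in (iii). Now put
\[
W=\sum_{n\ge1}\chi(\zeta/\delta_n)a_n(x)\zeta^n .
\]
As $\delta_n\to0$, the derivatives of order less than $n$ of the $n$th term tend to zero uniformly, even after division by $w^n$. Choose $\delta_n\le\delta$ so that they are bounded by $2^{-n}\delta w^n$. The sum is then negligible and has the required Taylor series on $\Sigma$, which gives (i)--(iii).
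\end{proof}

\end{document}
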